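\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\newtheorem{para}[thm]{--}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title{The discriminant exponent for Euclidean minima\\ in mixed signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a number field $K$ of degree $n$ with $s$ complex places and at least one real place has Euclidean minimum $O_n\big(d_K^{(n-1)/(2n-2-s)}\big)$. The exponent never exceeds $2/3$, and for $s\geq2$ it is smaller than that of Davenport and Swinnerton-Dyer. The bound holds for all orders, and for orders it is sharp in each of these signatures. We also lower the known exponent for general lattices in many signatures, and show that the constant in Davenport's inequality grows at most exponentially with $n$, which answers a question of Bayer-Fluckiger, Borello and Jossen.
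\end{abstract}

\section{Introduction}

Consider a number field $K$ with $r$ real and $s$ complex places, hence of degree $n=r+2s$. We write $\OO_K$ for its ring of integers, and $d_K$ and $N$ for the absolute values of its discriminant and its norm. The quality of division with remainder in $\OO_K$ is measured by the \emph{Euclidean minimum}
$$M(K):=\sup_{x\in K}\inf_{c\in\OO_K}N(x-c).$$
For totally real fields, Chebotarev proved $M(K)\le 2^{-n/2}d_K^{1/2}$ (see \cite{Dav46}). Complex places lead to larger exponents. Making a theorem of Davenport \cite{Dav52} explicit, Bayer-Fluckiger, Borello and Jossen \cite{BBJ} obtained
\begin{equation}\label{eq:BBJ}
M(K)\le 2^{\frac{-sn}{r+s}}\cdot\big(\tfrac12\sqrt n\big)^n\cdot d_K^{\frac n{2(r+s)}}\qquad(n\geq4).
\end{equation}
Dubickas, Sha and Shparlinski \cite{DSS} improved the constant. If the constant is left unspecified, the best exponent in the literature is, to our knowledge, that of Davenport and Swinnerton-Dyer \cite{DSD}:
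\begin{equation}\label{eq:DSD}
M(K)\le C_n\cdot d_K^{\max\left(\frac{n-1}{2(r+s)},\,\frac{r+s}{2r+s}\right)}.
\end{equation}
For fixed $r$, both exponents tend to $1$ as $s$ grows. The following special case of our main result (Theorem \ref{thm:main}) shows that a single real place brings the exponent down to $\frac23$.

\begin{thm*}
For each $n$ there is a constant $C_n$ such that every number field $K$ of degree $n$ and signature $(r,s)$ with $r\geq1$ satisfies
$$M(K)\le C_n\cdot d_K^{\frac{n-1}{2n-2-s}}\le C_n\cdot d_K^{\frac23}.$$
\end{thm*}

This exponent is smaller than the one in \eqref{eq:BBJ} when $s\geq1$, and smaller than the one in \eqref{eq:DSD} when $s\geq2$. Nothing is assumed about the subfields of $K$. The same bound holds for arbitrary orders, and for orders it is sharp up to the constant in every signature with $r\geq1$. Sharpness for maximal orders follows from the $abc$ conjecture. For $r=0$, CM fields show that the known exponent $1$ cannot be lowered. The best exponent for orders is thereby determined in every signature.

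Our proof gives no value for $C_n$. By a separate argument (Theorem \ref{thm:explicit}) we show that the factor of size $n^{n/2}$ in \eqref{eq:BBJ} can be removed: every number field with $s\geq 1$ satisfies
\begin{equation}\label{eq:explicit}
M(K)\le\big((8/\pi^2)^s\cdot d_K\big)^{\frac n{2(r+s)}}.
\end{equation}

\medskip\noindent\textbf{Convention:} We assume $n\geq2$. Lattices have full rank, and $C_n$ stands for constants which depend only on $n$.

\section{Inhomogeneous minima and their exponents}

\begin{para}
We regard $V=\R^r\oplus\C^s$ as an algebra, denote its factors by $V_v$, and call the indices $v$ \emph{places}. Put $n_v=\dim_\R V_v$ and $N(x)=\prod_v|x_v|^{n_v}$. Duals and orthogonal complements refer to the trace form $\Tr(xy)$. A lattice $\Lambda\subseteq V$ has a covolume $\det\Lambda$, and homogeneous and inhomogeneous minima
$$m(\Lambda)=\inf_{0\neq u\in\Lambda}N(u),\qquad M(\Lambda)=\sup_{x\in V}\inf_{u\in\Lambda}N(x-u).$$
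An order $\OO$ of absolute discriminant $d_\OO$ in a field of signature $(r,s)$ is such a lattice, with $m(\OO)=1$ and $\det\OO=2^{-s}d_\OO^{1/2}$. Clearly $M(K)\le M(\OO_K)$.
\end{para}

\begin{para}
Two problems are raised in \cite{BBJ}. The first (Question 2.7 there) concerns the least constant $c_{r,s}$ such that
$$m(\Lambda)^{\frac s{r+s}}\cdot M(\Lambda)\le c_{r,s}\cdot(\det\Lambda)^{\frac n{r+s}}$$
for all lattices. It asks whether $c_{r,s}\le a^rb^s$ for some $a$ and $b$, and proposes values for them. By Theorem \ref{thm:explicit} and Chebotarev's theorem, such a bound holds for every $a>1/\sqrt2$, with an explicit $b$. We do not reach the proposed values.

The second (Question 2.9 there) asks for the infimum $\alpha_{r,s}$ of the exponents $\alpha$ such that $M(\Lambda)=O((\det\Lambda)^\alpha)$ for all lattices with $m(\Lambda)=1$. The theorem of \cite{DSD} behind \eqref{eq:DSD} is $\alpha_{r,s}\le\max\big(\frac{n-1}{r+s},\frac{2(r+s)}{2r+s}\big)$. For $r\geq1$ we obtain
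\begin{equation}\label{eq:alpha}
\frac{2n-2}{2n-2-s}\le\alpha_{r,s}\le\frac{2(r+s)}{2r+s}
\end{equation}
from Theorem \ref{thm:lattices} and Proposition \ref{prop:sharp}. The upper bound improves on \cite{DSD} when $(r-1)(s-2)>2$, and the two bounds coincide when $s=1$.
\end{para}

\begin{que}
The following two points are not settled here. Is the lower bound in \eqref{eq:alpha} an equality for $s\geq2$? Does Theorem \ref{thm:main} extend to all totally complex fields other than CM fields?
\end{que}

\begin{para}
Here is the plan of the proof. A box of volume about $\det\Lambda$ whose translates cover $V$ gives a bound on $M(\Lambda)$, which is good if the sides of the box at each complex place have similar lengths. In \S\ref{sec:rigid} we choose a box whose shape cannot be improved. If it is still far from round, then both $\Lambda$ and its dual have many short vectors in a second box. Products of these vectors are orthogonal to all small elements of the order, and this forces the discriminant to be large.

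We count the products with an addition theorem for subspaces of a field. Such theorems have been applied to successive minima of orders by Vemulapalli \cite{Vem}, following Lenstra. In general their conclusions are weakened by subfields. We avoid this loss by using one real place to arrange the hypothesis of Kemperman's theorem, in which subfields play no role.
\end{para}

\section{Successive minima up to bounded factors}\label{sec:minima}

\begin{para}
To discard bounded factors rigorously, we fix a non-principal ultrafilter on $\mathbb N$. A sequence of numbers, vectors, lattices, sets or functions, taken up to agreement on a member of the ultrafilter, is called an \emph{internal} number, vector, and so on. Classical results apply to internal objects term by term. In particular, internal functions obey the intermediate value theorem if they are continuous, and come within $1$ of their infimum if they are bounded below.

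Let ${}^*\R$ be the ordered field of internal real numbers, $\fo$ its valuation ring of bounded elements, and $\fm$ the ideal of infinitesimals. Then $\fo/\fm=\R$, and the only internal integer in $\fm$ is $0$. The additive group $\Gamma={}^*\R/\fo$ is ordered and divisible. For an internal real or complex number $x$ we put
$$\deg x=\log|x|\bmod\fo\ \in\ \Gamma\cup\{-\infty\}.$$
For $a\in\Gamma$, the symbol $T^a$ denotes a positive number of degree $a$. To prove a uniform estimate $f\le C_n f'$, it suffices to prove $\deg f\le\deg f'$ along every sequence of examples of a fixed signature. Accordingly, in \S\S\ref{sec:minima}--\ref{sec:rigid} the space $V$ is taken over ${}^*\R$, and $\Lambda$ is an internal lattice. A subspace is \emph{rational} if it is spanned by lattice vectors.
\end{para}

\begin{para}\label{par:bodies}
A \emph{body} is the $\fo$-span $D$ of a basis of a vector space. A Minkowski reduced basis has bounded orthogonality defect. So there are a basis $b_1,\dots,b_n$ of $\Lambda$ and elements $m_1\le\dots\le m_n$ of $\Gamma$ such that the $T^{-m_k}b_k$ form an $\fo$-basis of $D$. We call the $m_k$ the \emph{minima} of $D$. They satisfy
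$$\textstyle\sum_k m_k=\deg\det\Lambda-\deg\vol D.$$
The span of $\Lambda\cap T^aD$ is the span of the $b_k$ with $m_k\le a$. These subspaces form the \emph{flag of minima}. The dual body $D^*=\{\xi:\Tr(\xi D)\subseteq\fo\}$ has minima $-m_k$ with respect to $\Lambda^*$.

We call $D$ \emph{balanced} if all its minima vanish. Equivalently, $D$ contains $n$ independent lattice vectors and $\deg\vol D=\deg\det\Lambda$. If $W$ is rational and two of the three bodies $D\cap W$, $D$, $D/(D\cap W)$ are balanced for the induced lattices, then so is the third. Indeed, volumes and covolumes are multiplicative. The quotient inherits spanning lattice vectors from $D$, and the case of $D\cap W$ is dual to this. In the remaining case, lattice vectors in the quotient body lift to $\Lambda\cap D$ because $W=(\Lambda\cap W)+(D\cap W)$.
\end{para}

\begin{defn}
A \emph{frame} is a basis $(e_k)$ of $V$ such that each $e_k$ lies in some $V_v$, and such that at each complex place the sine of the angle between the two vectors is not infinitesimal. A \emph{box} is a body $D=\bigoplus D_v$ spanned by a frame. Its \emph{eccentricity} at a complex place with frame vectors $e_k,e_{k'}$ is $|\deg e_k-\deg e_{k'}|$. For $\rho\in\Gamma^n$, we write $D[\rho]$ for the box with frame $(T^{\rho_k}e_k)$.
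\end{defn}

The eccentricity equals $2\max_{x\in D_v}\deg x-\deg\vol D_v$, so it does not depend on the frame. Every box has an orthogonal frame, and the dual of a frame is a frame. If $E(D)$ denotes the sum of the eccentricities, then
\begin{equation}\label{eq:norm}
\deg N(x)\le\deg\vol D+E(D)\qquad\text{for }x\in D.
\end{equation}
A balanced box $B$ contains a fundamental parallelepiped of $\Lambda$. Hence
\begin{equation}\label{eq:cover}
\deg M(\Lambda)\le\deg\det\Lambda+E(B).
\end{equation}

\begin{para}
Let $D$ be a box with a frame. A subspace $W$ has a reduction $\overline W\subseteq D/\fm D=\R^n$ of the same dimension, namely the image of $W\cap D$. A set of indices $J$ is a \emph{pivot set} for $W$ if $\overline W$ projects isomorphically onto $\R^J$. We say that $W$ is \emph{aligned with $J$} if $\overline W=\R^J$.

If $W'\subseteq W$, then every pivot set for $W$ contains one for $W'$. So each flag $(W_j)$ has nested pivot sets $(J_j)$. These determine an \emph{echelon basis} of $D$,
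\begin{equation}\label{eq:echelon}
\ell_k=e_k+\sum_{l\notin J_j}L_{lk}e_l\in W_j\qquad(k\in J_j\setminus J_{j-1}),
\end{equation}
with $L_{lk}\in\fo$. The space $W_j$ is aligned with $J_j$ exactly when $L_{lk}\in\fm$ for all $k\in J_j$ and $l\notin J_j$.
\end{para}

The next lemma is a version of an argument of Davenport \cite{Dav36}.

\begin{lem}\label{lem:exchange}
Let $D$ be a box with a frame, and let $0=W_0\subset\dots\subset W_p=V$ be rational subspaces with nested pivot sets $J_j$. Let $m_1\le\dots\le m_p$ be such that $T^{m_j}D$ induces a balanced body on $W_j/W_{j-1}$. Put $\rho_k=m_j$ for $k\in J_j\setminus J_{j-1}$. Then $D[\rho]$ and all $D[\rho]\cap W_j$ are balanced. Moreover, $W_j$ is aligned with $J_j$ in $D[\rho]$ if it is so in $D$, or if $m_j<m_{j+1}$.
\end{lem}

\begin{proof}
In the frame of $D[\rho]$, the off-diagonal coordinates of $T^{\rho_k}\ell_k$ are $T^{\rho_k-\rho_l}L_{lk}\in\fo$. So these vectors form the echelon basis of $D[\rho]$, which gives the assertion on alignment. It also shows that $D[\rho]$ and $T^{m_j}D$ induce the same body on $W_j/W_{j-1}$. Now apply \ref{par:bodies}.
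\end{proof}

\begin{rem}\label{rem:uniform}
The lemma applies to the flag of minima of any box, so balanced boxes exist. Since it holds along every sequence, there is a real constant $C=C(n)$ with the following property. If the vectors of an orthogonal frame are multiplied, in a suitable order, by the usual successive minima of their parallelepiped, then all successive minima of the new parallelepiped lie in $[C^{-1},C]$. In particular, every balanced box has an orthogonal frame whose parallelepiped has its successive minima in $[C^{-1},C]$.
\end{rem}

\section{Rigid boxes}\label{sec:rigid}

Throughout this section we assume that $N$ does not vanish on $\Lambda\setminus\{0\}$.

\begin{para}
Give each real place $v$ a bound $h_v\in\Gamma\cup\{+\infty\}$, to be chosen later. The \emph{cost} $y_v(B)$ of a box $B$ at a complex place is its eccentricity. At a real place with frame vector $e_k$, it is $\max(0,\deg e_k-h_v)$.

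Let $B$ be balanced, and let $F$ be a set of places, called \emph{marked}, whose costs are positive and larger than those of all other places. Define the \emph{level} of a frame vector $e_k\in V_v$ by
$$\pi_k=\begin{cases}0&\text{if }v\notin F,\\-y_v(B)&\text{if $v\in F$ is complex and $e_k$ is the shorter vector at $v$},\\ y_v(B)&\text{otherwise.}\end{cases}$$
Put $I_a=\{k:\pi_k\le a\}$ for $a\in\Gamma$. At a place of positive eccentricity, the line spanned by the reduction of the shorter vector depends only on $B_v$. So alignment with $I_a$ does not depend on the frame.
\end{para}

\begin{defn}
A \emph{marked box} is such a pair $(B,F)$ together with an increasing family of rational subspaces $(W_a)_{a\in\Gamma}$, such that $W_a$ is aligned with $I_a$ and $B\cap W_a$ is balanced.

Let $\mu$ be the cost of a marked place. An \emph{improvement at level $\mu$} is a balanced box $B'$ such that:
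\begin{enumerate}
\item $B'_v=B_v$ whenever $y_v(B)>\mu$;
\item $W_a$ is aligned with $I_a$ in $B'$ for $a<-\mu$ and for $a\geq\mu$;
\item $y_v(B')\le\mu$ at all places with $y_v(B)\le\mu$, and $B'$ has cost $\mu$ at fewer places than $B$.
\end{enumerate}
The marked box is \emph{rigid} if it has no improvement at any level.
\end{defn}

In the echelon basis \eqref{eq:echelon} of a marked box, all $L_{lk}$ are infinitesimal. Rigidity makes this quantitative.

\begin{lem}\label{lem:decay}
Let $B$ be a rigid marked box, and let $c\geq0$ be such that $y_v\le c$ for $v\notin F$ and $y_v>c$ for $v\in F$. Put $p_k=\operatorname{sgn}(\pi_k)(|\pi_k|-c)$. At each marked complex place $v$, one can add to the shorter frame vector a multiple of the longer one, with coefficient of degree at most $-y_v$, so that
$$\deg L_{lk}\le p_k-p_l\qquad\text{whenever }\pi_k<\pi_l.$$
\end{lem}

\begin{proof}
Let $e_k$ be the shorter and $e_l$ the longer vector at a marked complex place $v$. If $\deg L_{lk}\le-y_v$, replace $e_k$ by $e_k+L_{lk}e_l$. This gives another frame of $B$, changes only row $l$ of $L$, and makes $L_{lk}$ vanish. We may thus assume that
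\begin{equation}\label{eq:same}
L_{lk}=0\quad\text{or}\quad\deg L_{lk}>-y_v
\end{equation}
for each such pair.

Suppose that one of the asserted inequalities fails. We construct $q\in\Gamma^n$, with $q_k$ a nondecreasing function of $\pi_k$. Start from $q=0$, and widen the gaps between consecutive levels one after another, each up to the corresponding gap of $p$ minus a small $\epsilon>0$. Stop as soon as one of the inequalities
$$\deg L_{lk}\le q_k-q_l\qquad(\pi_k<\pi_l)$$
becomes an equality. This happens if $\epsilon$ is small enough. Call the pairs $(l,k)$ with equality \emph{tight}. For a tight pair, $t=q_l-q_k$ satisfies
\begin{equation}\label{eq:t}
0<t<p_l-p_k\le\pi_l-\pi_k.
\end{equation}
The vectors $T^{-q_k}\ell_k$ form an echelon basis of $D=B[-q]$. Its off-diagonal entries are units precisely at the tight pairs.

Let $\mu$ be the largest value of $\max(-\pi_k,\pi_l)$ over all tight pairs. If some tight pair has $\pi_k=-\mu$, fix such a $k$ and choose a tight pair $(l,k)$ with $\pi_l$ minimal. Otherwise fix an $l$ occurring in a tight pair with $\pi_l=\mu$, and choose a tight pair $(l,k)$ with $\pi_k$ maximal.

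We claim that $(I_a\setminus\{k\})\cup\{l\}$ is a pivot set for $W_a$ in $D$ whenever $\pi_k\le a<\pi_l$. Consider the corresponding minor of the echelon matrix modulo $\fm$. In the first case, column $k$ has its only nonzero entry in row $l$. In the second case, first remove the rows and columns indexed by $I_{\pi_k}\setminus\{k\}$, which split off as a unitriangular block. Then row $l$ has its only nonzero entry in column $k$. In both cases the complementary minor is unitriangular, which proves the claim.

Use these pivot sets, and the sets $I_a$ for all other $a$. Lemma \ref{lem:exchange} then gives a balanced box $B'$, which arises from $B$ on multiplying $e_k$ by $T^t$ and $e_l$ by $T^{-t}$. It satisfies condition (1). It also satisfies (2), since by the choice of $\mu$ the subspaces in question are aligned in $D$.

It remains to check (3). If $k$ and $l$ belong to the same place, then $t<\mu$ by \eqref{eq:same}, and the new cost is $|\mu-2t|<\mu$. Suppose that they belong to different places. At those which are marked, the new cost is at most $|\pi_k+t|$ or $|\pi_l-t|$ respectively, and this is less than $\mu$ by \eqref{eq:t}. If one of them is unmarked, then $t<\mu-c$, and its new cost is at most $c+t<\mu$. At least one of the places had cost $\mu$ in $B$. So $B'$ is an improvement, a contradiction.
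\end{proof}

\begin{prop}\label{prop:rigid}
Let $R$ be a set of real places and let $\eta\in\Gamma$ be positive. There are bounds $h_v$, equal to $+\infty$ for $v\notin R$, and a rigid marked box whose unmarked places have cost $0$, such that $y_v\geq y_w-\eta$ for all $v\in R$ and all complex places $w$.
\end{prop}

\begin{proof}
Start with any balanced box, with $F=\varnothing$ and all $h_v=+\infty$. We enlarge $F$ in rounds, preserving rigidity. The places marked in the first round will be complex, and we call their cost $y^*$. Every round which begins with $R\not\subseteq F$ will mark only places of cost greater than $y^*-\eta$.

Let $B$ be the current rigid marked box. If all places are marked, we stop. Otherwise choose $c$ strictly between the unmarked and the marked costs. If $F\neq\varnothing$ and $R\not\subseteq F$, we take $c>y^*-\eta$.

\medskip\noindent\emph{Step 1: the competing boxes.}
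Fix the frame vectors at the marked places. Put $X=\bigcup_{a<0}W_a$, $Z=W_0$ and $V'=\bigoplus_{v\notin F}V_v$. Identify $Z/X$ with $V'$ by choosing the representative whose coordinates of negative level vanish, and projecting it to $V'$. This gives an internal lattice $\Lambda'$ in $V'$.

For a box $B'$ in $V'$, let $\widehat{B'}$ be its sum with the marked components of $B$. Suppose that the flag $(W_a)$ is aligned in $\widehat{B'}$. Then $\widehat{B'}$ induces the same bodies as $B$ on $X$ and on $V/Z$, and it induces $B'$ on $Z/X$. So $\widehat{B'}$ is balanced if and only if $B'$ is.

Let $\mathcal C$ be the set of balanced boxes $B'$ with all costs at most $c$ for which the flag is aligned in $\widehat{B'}$. For $B'\in\mathcal C$, the marked box $\widehat{B'}$ is rigid, since it has the same improvements as $B$. By Lemma \ref{lem:decay} there is a $\beta>0$, independent of $B'\in\mathcal C$ and of its frame, such that all $L_{lk}$ have degree at most $-2\beta$. Here we use that the change of frame in that lemma alters $L$ only by terms of degree at most $-y_v$.

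Let $\mathcal I$ be the set of orthogonal frames of $V'$ which satisfy the bounds of Remark \ref{rem:uniform} for $\Lambda'$, and for which all $|L_{lk}|$ are at most $T^{-\beta}$. This set is internal. Every member of $\mathcal C$ has a frame in $\mathcal I$. Conversely, every frame in $\mathcal I$ with costs at most $c$ spans a member of $\mathcal C$.

\medskip\noindent\emph{Step 2: minimising the cost.}
After lifting the $h_v$ to ${}^*\R \cup\{+\infty\}$, we may regard costs as internal functions on $\mathcal I$. Suppose that $F\neq\varnothing$ and $R\not\subseteq F$. We then replace $h_v$ by $\min(h_v,t)$ for $v\in R\setminus F$, where $t\in{}^*\R$ is chosen as follows.

Let $f(t)$ be the infimum over $\mathcal I$ of the largest resulting cost. The function $f$ is internal and $1$-Lipschitz, and it is smaller than $c$ for large $t$. It exceeds $c$ for very negative $t$, because all the boxes $\widehat{B'}$ contain a fixed nonzero lattice vector of $X$, and no coordinate of that vector at a real place vanishes. Choose $t$ so that $f(t)$ has class $c$. With the new costs, $\mathcal C$ shrinks to a nonempty set, all of whose members have largest cost $c$. Raising unmarked costs creates no improvements, so rigidity is preserved.

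In all cases, taking an infimum over $\mathcal I$ shows that the largest cost attains a minimum $\mu$ on $\mathcal C$. Choose $B'\in\mathcal C$ with largest cost $\mu$, attained at as few places as possible. If $\mu=0$, we stop with $\widehat{B'}$. This can only happen when $F=\varnothing$ or $R\subseteq F$, and the proposition then holds. If $\mu>0$, we mark the places of cost $\mu$.

\medskip\noindent\emph{Step 3: extending the flag.}
Let $S$ and $S'$ be the sets of indices which now have level $-\mu$ and $\mu$. For small $\epsilon>0$, the minima of $B'[\epsilon1_S]$ lie in $[-\epsilon,0]$ and have sum $-|S|\epsilon$. Lemma \ref{lem:exchange}, applied to the flag of minima, gives a balanced box $B'[\epsilon1_S+\rho]$, where $\rho$ is an arrangement of these minima.

This box lies in $\mathcal C$. Its costs are at most $\mu$ at the newly marked places and less than $\mu$ at the others. By the choice of $B'$, none of the former costs has dropped. Hence $\rho_k=-\epsilon$ for $k\in S$, and so $\rho=-\epsilon1_S$. The lemma thus provides a rational subspace $X'\subseteq V'$ which is aligned with $S$ in $B'$, and for which $B'\cap X'$ is balanced.

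In the same way, $B'[-\epsilon1_{S'}]$ provides a rational subspace $Z'$ aligned with the complement of $S'$, for which $B'\cap Z'$ is balanced. The spaces $X'$ and $Z'^\perp$ are spanned by lattice vectors in $B'$ and in $B'^*$ respectively. The pairings between these vectors are infinitesimal integers, so $X'\subseteq Z'$.

Inserting the preimages of $X'$ and $Z'$ into the flag makes $\widehat{B'}$ a marked box for the enlarged set $F$. It has no improvement at the old levels. An improvement at level $\mu$ would come from a member of $\mathcal C$ and contradict the choice of $B'$. This completes the round, and there are at most $r+s$ rounds.
\end{proof}

\begin{para}\label{par:mirror}
Let $B$ be as in Proposition \ref{prop:rigid}, with the frame given by Lemma \ref{lem:decay} for $c=0$. Put
$$D=B[-\pi].$$
This box has the same eccentricities as $B$, with long and short sides exchanged. The vectors $T^{-\pi_k}\ell_k$ form an echelon basis of $D$, so $I_a$ is a pivot set for $W_a$ in $D$.

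Choose a basis $(b_k)$ of $\Lambda$ which spans $B$ and satisfies $b_k\in W_{\pi_k}$. Each $b_k$ is an $\fo$-combination of the $\ell_j$ with $\pi_j\le\pi_k$, so $T^{-\pi_k}b_k\in D$. Comparing volumes shows that these vectors form a basis of $D$. Thus \emph{the minima of $D$ are the $\pi_k$, and its flag of minima is $(W_a)$.}
\end{para}

The next lemma is where a real place is needed.

\begin{lem}\label{lem:pair}
In the situation of \ref{par:mirror}, let $v_0\notin R$ be a real place. Give its frame vector the index $0$, and put $D_t=D[t1_{\{0\}}]$. Let $\lambda>0$ be different from all $|\pi_k|$, and put $X=W_{-\lambda}$ and $Y=W_\lambda^\perp$. There are $t_+,t_-\in\Gamma$ and vectors
$$b\in\Lambda\cap T^{-\lambda}D_{t_+},\qquad\xi\in\Lambda^*\cap T^{-\lambda}D_{t_-}^*,\qquad\Tr(b\xi)\neq0,$$
such that, for both $t=t_+$ and $t=t_-$, the space $X$ is spanned by vectors in $\Lambda\cap T^{-\lambda}\fm D_t$, and $Y$ is spanned by vectors in $\Lambda^*\cap T^{-\lambda}\fm D_t^*$.
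\end{lem}

\begin{proof}
Let $t\geq0$, and let $(W'_a)$ be the flag of minima of $D_t$. Then $W_a\subseteq W'_a$. Also $X\cap D_t=X\cap D$, since the pivot set $I_{-\lambda}$ does not contain $0$. Put $i=\dim X$. As long as the $(i+1)$-th minimum of $D_t$ is at least $-\lambda$, we therefore have $W'_a=W_a$ for $a<-\lambda$. The sum of all minima is $\sum\pi_k-t$, so this condition fails for large $t$. By continuity there is $t=t_+$ for which the $(i+1)$-th minimum equals $-\lambda$. Choose $b\in\Lambda\cap T^{-\lambda}D_t$ outside $X$.

The assertion on $X$ is clear for this $t$. The assertion on $Y$ will follow once we show that $W'_\lambda=W_\lambda$.

Since $W_a\cap D\subseteq W'_a\cap D_t$, the coordinates indexed by $I_a\setminus\{0\}$ are linearly independent on the reduction of $W'_a$. Working downwards through the flag, we can thus choose nested pivot sets $J_a\supseteq I_a\setminus\{0\}$ for $W'_a$ in $D_t$. Lemma \ref{lem:exchange} gives a balanced box $B'=D_t[\rho]$ with
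$$\rho_k=\pi_k\ \text{ if }\pi_k<-\lambda,\qquad-\lambda\le\rho_k\le\pi_k\ \text{ for all other }k\neq0.$$

Consider a complex place $v$, with indices $k,k'$ of levels $y_v,-y_v$. The cost of $B'$ at $v$ is $|\rho_k-\rho_{k'}-y_v|$. This is at most $\lambda$ if $y_v<\lambda$, and it equals $|\rho_k|\le y_v$ if $y_v>\lambda$. At a real place with index $k\neq0$ the cost is at most $\max(0,\rho_k)$, and at $v_0$ it is $0$.

Suppose that $\rho_k<\pi_k$ for some $k$ with $\pi_k>\lambda$, and let $\mu$ be the largest such level. For $a\geq\mu$ we have $J_a\subseteq I_a$, hence $W'_a=W_a$ and $J_a=I_a$. The same equalities hold for $a<-\mu$. These subspaces are aligned in $B'$ by Lemma \ref{lem:exchange}. So $B'$ is an improvement at level $\mu$, which is impossible. It follows that $J_\lambda\subseteq I_\lambda$, and hence that $W'_\lambda=W_\lambda$.

The same construction for $\Lambda^*$ and $D^*$ gives $t_-\le0$ and a vector $\xi\in\Lambda^*\cap T^{-\lambda}D_{t_-}^*$ outside $Y$. After dualising, it also gives a balanced box $D_{t_-}[\rho]$ with
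$$\rho_k=\pi_k\ \text{ if }\pi_k>\lambda,\qquad\pi_k\le\rho_k\le\lambda\ \text{ for all other }k\neq0.$$
Places with $y_v<\lambda$ again have new cost at most $\lambda$. Among the places with $y_v>\lambda$, the real ones are unchanged and the complex ones have new cost $|\rho_{k'}|\le y_v$. As before, rigidity forces $\rho_{k'}=\pi_{k'}$ whenever $\pi_{k'}<-\lambda$. This proves the assertions on $X$ and $Y$ for $t_-$.

Finally, write $\Tr(b\xi)=\sum b^{(k)}\xi^{(k)}$, using coordinates in the frame of $D$ and in its dual. For $k\neq0$, both factors have degree at most $-\lambda$. Since $b\notin X$ and $\xi\notin Y$, we have $b\notin T^{-\lambda}D$ and $\xi\notin T^{-\lambda}D^*$. So $b^{(0)}$ and $\xi^{(0)}$ have degree greater than $-\lambda$. The term $k=0$ dominates, and the sum is not zero.
\end{proof}

\section{Proof of the Main Theorem}

We begin with what the construction gives for arbitrary lattices.

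\begin{thm}\label{thm:lattices}
Every lattice $\Lambda\subseteq\R^r\oplus\C^s$ with $m(\Lambda)=1$ satisfies
$$M(\Lambda)\le C_n\cdot(\det\Lambda)^{\frac{2(r+s)}{2r+s}}.$$
\end{thm}

\begin{proof}
We pass to an internal lattice and put $g=\deg\det\Lambda$. For $s=0$, the result is \eqref{eq:cover}. For $s\geq1$, apply Proposition \ref{prop:rigid} with $R$ the set of all real places. Let $y$ be the largest eccentricity of $B$, so that $E=E(B)\le sy$. By \ref{par:mirror}, the box $T^{-y}D$ contains a nonzero lattice vector, and $\deg\vol D\le g-r(y-\eta)$. Now \eqref{eq:norm} gives
$$0\le g-r(y-\eta)-ny+E,$$
whence $(2r+s)E\le s(g+r\eta)$. Since $\eta>0$ is arbitrary, \eqref{eq:cover} yields $\deg M(\Lambda)\le g+\frac s{2r+s}g$.
\end{proof}

For lattices in number fields we use the following linear form of Kemperman's theorem. We write $XY$ for the span of all products.

\begin{lem}[Eliahou--Lecouvey]\label{lem:EL}
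Let $X$ and $Y$ be $\Q$-subspaces of a number field, and put $H=X+Y+XY$. If $1\notin H$, then $\dim H\geq\dim X+\dim Y$.
\end{lem}

\begin{proof}
Apply Theorem 7.1 of \cite{EL} to $\Q\oplus X$ and $\Q\oplus Y$, whose product is $\Q\oplus H$.
\end{proof}

\begin{thm}[Main Theorem]\label{thm:main}
Let $\OO$ be an order in a number field $K$ of degree $n$ and signature $(r,s)$ with $r\geq1$, and let $\Lambda\subseteq K$ be a nonzero finitely generated $\OO$-module. Then
$$M(\Lambda)\le C_n\cdot\det\Lambda\cdot d_\OO^{\frac s{2(2n-2-s)}}.$$
In particular, $M(\OO)\le C_n\cdot d_\OO^{\frac{n-1}{2n-2-s}}$.
\end{thm}

\begin{proof}
We take $K$, $\OO$ and $\Lambda$ internal and put $g=\deg\det\OO=\frac12\deg d_\OO$. By \eqref{eq:cover} we may assume $s\geq1$. Fix a real place $v_0$, and apply Proposition \ref{prop:rigid} with $R$ the set of the other $r-1$ real places. Put $E=E(B)$.

Let $P$ be the box with components $P_v=\fo$ at the real places and $P_v=\fo+iT^{-y_v}\fo$ at the complex places. The boxes $D_t$ of Lemma \ref{lem:pair} have eccentricities $y_v$, so $P\cdot D_t\subseteq D_t$. Let $x_1\le\dots\le x_n$ be the minima of $P$ with respect to the lattice $\OO$. They are nonnegative because $m(\OO)=1$, and
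\begin{equation}\label{eq:sumx}
x_1+\dots+x_n=g+E.
\end{equation}

Let $\lambda>0$ be different from all $|\pi_k|$, and take $X,Y,b,\xi$ from Lemma \ref{lem:pair}. Let $\theta\in\OO\cap T^{2\lambda}P$. If $u$ and $w$ are spanning vectors of $X$ and $Y$ as in that lemma, for the appropriate choice of $t_\pm$, then
$$\Tr(\theta uw),\qquad\Tr(\theta bw),\qquad\Tr(\theta u\xi)$$
are infinitesimal. They are also internal integers, because $\theta\Lambda\subseteq\Lambda$. So they vanish. Writing $X_0=X\cap K$ and $Y_0=Y\cap K$, we conclude that $\OO\cap T^{2\lambda}P$ is orthogonal to
$$H=\xi X_0+bY_0+X_0Y_0\subseteq K.$$
The case $\theta=1$ shows that the trace vanishes on $H$, so $b\xi\notin H$. Lemma \ref{lem:EL}, applied term by term to $b^{-1}X_0$ and $\xi^{-1}Y_0$, gives
$$\dim H\geq\dim X+\dim Y=\#\{k:|\pi_k|>\lambda\}.$$
As the trace form is nondegenerate, it follows that
$$\#\{k:x_k\le2\lambda\}\le\#\{k:|\pi_k|\le\lambda\}.$$

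This holds for all but finitely many $\lambda>0$. Hence $x_k$ is at least twice the $k$-th smallest of the numbers $|\pi_j|$. Summing over $k$ and using \eqref{eq:sumx}, we get
$$g+E\ \geq\ 2\sum_k|\pi_k|\ =\ 4E+2\sum_{v\in R}y_v\ \geq\ 4E+2(r-1)\Big(\frac Es-\eta\Big).$$
Since $3s+2(r-1)=2n-2-s$, this says that $(2n-2-s)E\le s\big(g+2(r-1)\eta\big)$. We insert this into \eqref{eq:cover}. As $\eta>0$ is arbitrary, we obtain
$$\deg M(\Lambda)\le\deg\det\Lambda+\frac s{2n-2-s}\,g,$$
which proves the theorem.
\end{proof}

The theorem of the introduction is the case $\OO=\OO_K$. Its second inequality holds because $s\le(n-1)/2$.

We turn to sharpness, which for complex cubic forms goes back to Swinnerton-Dyer \cite{SD}. The polynomials below are of the kind introduced by Ankeny, Brauer and Chowla \cite{ABC}.

\begin{prop}\label{prop:sharp}
For every signature with $r\geq1$ there are orders $\OO$ of arbitrarily large discriminant with $M(\OO)\geq C_n^{-1}\cdot d_\OO^{\frac{n-1}{2n-2-s}}$.
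\end{prop}

\begin{proof}
Fix a real place $v_0$. Choose distinct even integers $c_v$ for $v\neq v_0$, those for the real places being smaller than those for the complex places. For a large even integer $f$, put
$$Q(x)=\prod_{v\neq v_0}(x-c_v)^{n_v},\qquad\Phi(x)=(x-f)Q(x)-1.$$
The polynomial $\Phi$ has one real root near $f$. Near $c_v$ it has $n_v$ roots, which satisfy $(x-c_v)^{n_v}\sim-1/(q_vf)$ with $q_v=\prod_{w\neq v,v_0}(c_v-c_w)^{n_w}$. For complex $v$ we have $q_v>0$, so these two roots are not real.

For large $f$, a nonconstant monic factor of $\Phi$ in $\Z[x]$ which omits the large root would have to equal a product of factors $x-c_v$. This contradicts $\Phi(c_v)=-1$. So $\Phi$ is irreducible, and a root $\theta$ generates an order $\OO=\Z[\theta]$ of signature $(r,s)$. From
$$\Phi'(\theta)=Q(\theta)+\sum_{v\ne v_0}\frac{n_v}{\theta-c_v}$$
we get $d_\OO=N(\Phi'(\theta))\asymp f^{n-1}f^{r+s-1}=f^{2n-2-s}$.

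Since $\Phi(1)$ is even, there is a ring homomorphism $\chi:\OO\to\Z/2\Z$. Choose $z_0\in K$ with $\Tr(z_0\omega)\equiv\frac12\chi(\omega)\bmod\Z$ for all $\omega\in\OO$. Let $z\in z_0+\OO^*$, where $\OO^*$ is the dual lattice. Then $|\Tr(z\varepsilon)|\geq\frac12$ for every unit $\varepsilon$ of $\OO$.

The elements $\theta-c_v$ are units. The matrix $\big(n_w\log|(\theta-c_v)_w|\big)_{v,w\neq v_0}$ differs by a bounded amount from $-\log f$ times the identity. We can therefore choose $\varepsilon$ such that
$$|(z\varepsilon)_w|\le\tfrac1{4n}\quad\text{and}\quad|(z\varepsilon)_w|^{n_w}\gg f^{-1}\qquad\text{for all }w\neq v_0.$$
The bound on the trace then forces $|(z\varepsilon)_{v_0}|\geq\frac14$, so that $N(z)\gg f^{-(r+s-1)}$. Since $\OO=\Phi'(\theta)\OO^*$, we conclude that $M(\OO)\gg f^{n-1}$.
\end{proof}

\begin{rem}
If the index $q=[\OO_K:\OO]$ is bounded for infinitely many $f$, the same lower bound holds for $M(K)$, because $q\OO_K\subseteq\OO$. We do not prove this boundedness unconditionally, but it follows from the $abc$ conjecture.

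Write $\Phi=Q\cdot(\psi-f)$ with $\psi=x-1/Q$. Let $G\in\Z[x]$ be a separable polynomial whose roots are the finite critical values of $\psi$. By Granville \cite{Gra}, the conjecture implies that $G(f)$ is a bounded multiple of a squarefree integer for infinitely many even $f$. For these $f$, each prime divides $d_\OO$ to a bounded power. If a large prime $p$ divided $q$, Dedekind's criterion would give a multiple root of $\Phi$ modulo $p$ all of whose unramified lifts are roots modulo $p^2$. One of these lifts is a critical point of $\psi$. Then $p^2$ would divide $G(f)$, which is excluded.
\end{rem}

\begin{rem}
The hypothesis $r\geq1$ is necessary. Fix a totally real field $K_0$ of degree $s$, and let $K=K_0(\sqrt{-q})$ for a large prime $q$. Then $\OO_K\subseteq\frac12\OO_{K_0}[\sqrt{-q}]$, so $N(\frac14\sqrt{-q}-c)\geq(q/16)^s\gg d_K$ for all $c\in\OO_K$. For $r=0$, the exponent in Theorem \ref{thm:lattices} and in Bayer-Fluckiger's bound $M(K)\le2^{-n}d_K$ \cite{Bay} is therefore optimal.
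\end{rem}

Our last result does not depend on \S\S\ref{sec:minima}--\ref{sec:rigid}. Its proof adds the homogeneous minimum to Chebotarev's argument (see \cite{Dav46}).

\begin{thm}\label{thm:explicit}
Let $s\geq1$ and $1\le\tau<2$. Every lattice $\Lambda\subseteq\R^r\oplus\C^s$ satisfies
$$m(\Lambda)^{\frac s{r+s}}\cdot M(\Lambda)\le\tau^{-\frac n2}\Big(\frac{32}{\pi^2(2-\tau)}\Big)^{\frac{sn}{2(r+s)}}(\det\Lambda)^{\frac n{r+s}}.$$
In particular, $c_{r,s}\le a^rb^s$ with $a=\tau^{-1/2}$ and $b=32/\big(\pi^2\tau(2-\tau)\big)$.
\end{thm}

\begin{proof}
We may assume $m(\Lambda)>0$. Take a coset of $\Lambda$ on which $N$ has infimum $M_0>0$, and a point $x$ in it for which $\delta=1-(M_0/N(x))^{2/n}$ is small. Put $\mu=(m(\Lambda)/N(x))^{1/n}$ and $\kappa=2/\tau-1$.

Every nonzero $z\in x^{-1}\Lambda$ satisfies $N(1-z^2)^{1/n}\geq1-\delta$ and $N(z^2)^{1/n}\geq\mu^2$. The geometric mean is superadditive, so some coordinate of $z$ satisfies
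\begin{equation}\label{eq:cheb}
|1-z_v^2|+\kappa|z_v|^2\geq1-\delta+\kappa\mu^2.
\end{equation}
Define $\beta>0$ by $2\beta^2/\tau=\kappa\mu^2-\delta$. The open ellipse with foci $\pm\sqrt\tau$ and minor semi-axis $\beta$ is given by $|w|^2+|w^2-\tau|<\tau+2\beta^2$. In it we have
$$|1-w^2|+\kappa|w|^2\le\tau^{-1}\big(|w^2-\tau|+|w|^2\big)<1+2\beta^2/\tau.$$
By \eqref{eq:cheb}, no nonzero vector of $x^{-1}\Lambda$ has all its coordinates in this ellipse. Minkowski's convex body theorem gives
$$(2\sqrt\tau)^r(\pi\beta\sqrt\tau)^s\le2^n\det\Lambda/N(x).$$
Letting $\delta$ tend to $0$, we obtain
$$\tau^{\frac{r+s}2}\Big(\frac{\pi^2(2-\tau)}{32}\Big)^{\frac s2}m(\Lambda)^{\frac sn}M_0^{\frac{r+s}n}\le\det\Lambda.$$
Taking the supremum over all cosets gives the first assertion. The second follows from $n\le2(r+s)$.
\end{proof}

The choice $\tau=1$ and $\Lambda=\OO_K$ gives \eqref{eq:explicit}. The corresponding constants in \cite{BBJ} and \cite{DSS} have size $n^{n/2+o(n)}$. So \eqref{eq:explicit} is the stronger bound in large degree, while theirs remain better in small degree.

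\begin{rem}
The table compares the exponents of $d_K$ in a few signatures.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$n$&$(r,s)$&\cite{BBJ}, \cite{DSS}&\cite{DSD}&Theorem \ref{thm:main}\\
\hline
$3$&$(1,1)$&$3/4$&$2/3$&$2/3$\\
$5$&$(1,2)$&$5/6$&$3/4$&$2/3$\\
$6$&$(2,2)$&$3/4$&$2/3$&$5/8$\\
$7$&$(3,2)$&$7/10$&$5/8$&$3/5$\\
$7$&$(1,3)$&$7/8$&$4/5$&$2/3$\\
$9$&$(1,4)$&$9/10$&$5/6$&$2/3$\\
$30$&$(10,10)$&$3/4$&$29/40$&$29/48$\\
\hline
\end{tabular}
\end{center}
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABC} N.~C. Ankeny, R. Brauer, S. Chowla, A note on the class-numbers of algebraic number fields, Amer. J. Math. 78 (1956), 51--61.

\bibitem{Bay} E. Bayer-Fluckiger, Upper bounds for Euclidean minima of algebraic number fields, J. Number Theory 121 (2006), 305--323.

\bibitem{BBJ} E. Bayer-Fluckiger, M. Borello, P. Jossen, Inhomogeneous minima of mixed signature lattices, J. Number Theory 167 (2016), 88--103; arXiv:1511.00908.

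\bibitem{Dav36} H. Davenport, Note on a result of Siegel, Acta Arith. 2 (1936), 262--265.

\bibitem{Dav46} H. Davenport, On a theorem of Tschebotareff, J. London Math. Soc. 21 (1946), 28--34.

\bibitem{Dav52} H. Davenport, Linear forms associated with an algebraic number-field, Quart. J. Math. Oxford (2) 3 (1952), 32--41.

\bibitem{DSD} H. Davenport, H.~P.~F. Swinnerton-Dyer, Products of inhomogeneous linear forms, Proc. London Math. Soc. (3) 5 (1955), 474--499.

\bibitem{DSS} A. Dubickas, M. Sha, I.~E. Shparlinski, Euclidean minima of algebraic number fields, arXiv:2307.10880.

\bibitem{EL} S. Eliahou, C. Lecouvey, On linear versions of some addition theorems, Linear Multilinear Algebra 57 (2009), 759--775; arXiv:0802.3523.

\bibitem{Gra} A. Granville, $ABC$ allows us to count squarefrees, Internat. Math. Res. Notices (1998), no.~19, 991--1009.

\bibitem{SD} H.~P.~F. Swinnerton-Dyer, The inhomogeneous minima of complex cubic norm forms, Proc. Cambridge Philos. Soc. 50 (1954), 209--219.

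\bibitem{Vem} S. Vemulapalli, Bounds on successive minima of orders in number fields and scrollar invariants of curves, preprint, 2022.

\end{thebibliography}

\end{document}
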